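\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assumption}{Assumption}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\D}{\mathbb D}
\newcommand{\G}{\mathbb G}
\newcommand{\R}{\mathbf R}
\newcommand{\Lto}{\stackrel{L}{\rightarrow}}
\newcommand{\pf}[1]{\medskip\noindent{\sc #1:}}

\begin{document}
\title{Tuning-Free Inference on Directionally Differentiable Functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\hat\theta_n$ be an asymptotically Gaussian estimator of a Banach space valued parameter $\theta_0$, and let $\phi$ be convex and Lipschitz. The standard bootstrap fails at the kinks of $\phi$, and the general remedies rely on a tuning sequence. We show that no such sequence is needed. We construct an explicit, nonrandomized $p$-value for $\phi(\theta_0)$ by conditioning on a gradient flow line of the bootstrap average of $\phi$. In the Gaussian model it is valid at every parameter value, in finite or infinite dimension, and it is exactly uniform at conical points. The associated confidence bound is uniformly asymptotically valid and has exact coverage at every nondegenerate point, kink or not, in general up to an arbitrarily small multiple of the sampling error. It reduces to the Delta method bound whenever $\phi$ is locally linear. As an application, we obtain a test of membership in a closed convex subset of $\R^d$ that controls size uniformly over all such sets and is asymptotically exact at every boundary point.
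\end{abstract}

\section{Introduction}

Many parameters in econometrics have the form $\phi(\theta_0)$, where $\phi$ is known but has kinks and $\theta_0$ admits an estimator satisfying
\begin{equation}
r_n\{\hat\theta_n-\theta_0\}\Lto\G
\end{equation}
for a centered Gaussian $\G$. Moment inequalities, stochastic dominance and shape restrictions all lead to such parameters. Fang and Santos (2019) organized these problems around the directional derivative $\phi'_{\theta_0}$. They proved that the standard bootstrap is consistent only when $\phi'_{\theta_0}$ is linear on the support of $\G$. They also proved that consistency is restored by applying an estimator of $\phi'_{\theta_0}$ to the bootstrap draws, and that the resulting test controls size locally when $\phi'_{\theta_0}$ is convex.

The derivative is discontinuous in $\theta_0$, so estimating it means deciding how close to a kink counts as being at the kink. The decision is made by a tuning sequence, such as a selection threshold, a contact set bandwidth, a step size or a subsample size. Theory restricts only the rate of this sequence, while the outcome of the test depends on its value. One would like a procedure that makes no such decision, is uniformly valid, is not conservative at any fixed $\theta_0$, and loses nothing where $\phi$ is smooth. To our knowledge, nonrandomized procedures with these properties are known only for finitely many linear inequalities (Cox and Shi, 2023; Andrews, Roth and Pakes, 2023).

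This paper gives such a procedure for every convex Lipschitz function on a Banach space. The class contains all six leading examples of Fang and Santos, as well as their convex set problem. For an observation $x$ with Gaussian noise $\G$, let
\[
u(x,s)=E[\phi(x+s\G)],\qquad m(x)=u(x,1)-2\,\partial_su(x,1),
\]
and let $x_t$ solve $\dot x_t=E[\phi(x_t+\G)\G]$ with $x_0=x$. Our $p$-value for the hypothesis $\phi(\theta_0)\le c$ is
\begin{equation}\label{intro}
p(x,c)=\frac{\int_0^\infty\exp\{\int_0^t(c-m(x_\tau))d\tau\}\,dt}{\int_{-\infty}^\infty\exp\{\int_0^t(c-m(x_\tau))d\tau\}\,dt}~.
\end{equation}
In applications $x=\hat\theta_n$, and the expectations are taken over multiplier bootstrap draws. Only values of $\phi$ are required.

Our first main result concerns the Gaussian model. There \eqref{intro} is a valid $p$-value for every $\theta_0$, and it is exactly uniform whenever $\phi$ is a nonconstant cone with vertex $\theta_0$. The reason is that, given the curve $\{x_t\}$, the position of the observation on the curve then follows a one-parameter exponential family whose parameter is $\phi(\theta_0)$. All other features of $\theta_0$ drop out. For general convex $\phi$ this identity becomes an inequality in the direction that protects the size.

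We next show that these properties survive under weak convergence and an estimated covariance. The confidence bound obtained by inverting \eqref{intro} is uniformly asymptotically valid. Since every directional derivative is a cone, it is also asymptotically exact at every fixed $\theta_0$ at which $\phi'_{\theta_0}(\G)$ is nondegenerate. It is equivalent to the Delta method bound along every sequence on which $\phi$ becomes locally linear, however slowly. At a kink, its distance below $\phi(\hat\theta_n)$ is at most four times that of the infeasible bound that knows $\phi'_{\theta_0}$. In full generality the coverage statements allow an arbitrarily small multiple of $1/r_n$ as a tolerance, and we give conditions under which the tolerance is zero.

These conditions hold for testing whether a vector with nonsingular asymptotic covariance lies in a closed convex set. We obtain a test with no constants to choose whose size is controlled uniformly over all such sets, and whose rejection probability tends to the nominal level at every boundary point. We also show, by a separate and simpler device, that pointwise exact inference without tuning is possible for nonconvex $\phi$ if randomization is accepted.

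In related work, tuning sequences underlie the methods of D\"umbgen (1993), Andrews and Soares (2010), Linton, Song and Whang (2010), Andrews and Shi (2013), Hong and Li (2018) and Fang and Seo (2021). Several of these are uniformly valid. For finitely many inequalities, Andrews and Barwick (2012) and Romano, Shaikh and Wolf (2014) replace the sequence by a constant and a size correction. Closest to our work are the conditional tests of Al Mohamad et al.\ (2020), Cox and Shi (2023) and Andrews, Roth and Pakes (2023), which exploit the faces of a polyhedron, and the exact pivot of Taylor, Loftus and Tibshirani (2016) for the maximum of a smooth Gaussian process under a global null. We take from them the idea of conditioning on a one-dimensional set. Luedtke and van der Laan (2018) obtain asymptotically normal statistics for maxima by a sequential method whose output depends on the ordering of the data, and Bai et al.\ (2026) test linear systems by sample splitting.

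Several of our ingredients have precedents. The function $u(\cdot,1)$ is the bagged version of $\phi$ (Breiman, 1996), and the covariance formula for its gradient is used by Efron (2014). Extrapolation in the bootstrap scale appears in Shimodaira (2008), and integral curves of an efficient gradient appear in van der Laan and Gruber (2016). Change of variables formulas for flows on Gaussian spaces go back to Cruzeiro (1983).

Section 2 introduces the setting. Section 3 constructs the $p$-value and states its properties. Section 4 treats convex set membership. Proofs are in the Appendix.

\section{Setup and Background}

\subsection{General Setup}

Let $\D$ be a Banach space with norm $\|\cdot\|$, not necessarily separable. Let $\mathcal G$ be the set of tight centered Gaussian laws on $\D$, degenerate ones included. We give $\mathcal G$ the bounded Lipschitz metric $d_{\rm BL}$, defined through the class ${\rm BL}_1$ of functions that are bounded by one and $1$-Lipschitz. The data have an unknown law $P\in\mathbf P$ and need not be independent. Probabilities and expectations are outer ones where necessary. We write $\Phi$ for the standard normal cdf and $z_{1-\alpha}=\Phi^{-1}(1-\alpha)$.

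\begin{assumption}\label{a1}
$\phi:\D\to\R$ is convex, and $|\phi(x)-\phi(y)|\le K\|x-y\|$ for all $x,y\in\D$.
\end{assumption}

\begin{assumption}\label{a2}
There are $r_n\uparrow\infty$ and, for each $P\in\mathbf P$, elements $\theta(P)\in\D$ and $\gamma_P\in\mathcal G$ such that:
(i) $\sup_{P}\sup_{g\in{\rm BL}_1}|E_P[g(r_n\{\hat\theta_n-\theta(P)\})]-\int g\,d\gamma_P|\to0$;
(ii) $\{\gamma_P:P\in\mathbf P\}$ is uniformly tight;
(iii) $\hat\gamma_n\in\mathcal G$ is a function of the data with $\sup_PP(d_{\rm BL}(\hat\gamma_n,\gamma_P)>\epsilon)\to0$ for every $\epsilon>0$.
\end{assumption}

Under Assumption \ref{a1} the derivative $\phi'_\theta(h)=\lim_{t\downarrow0}\{\phi(\theta+th)-\phi(\theta)\}/t$ exists everywhere, and it is convex and positively homogeneous in $h$. Assumption \ref{a2}(iii) asks for a consistent bootstrap whose draws are Gaussian given the data. In $\R^d$ one takes $\hat\gamma_n=N(0,\hat\Sigma_n)$. For an empirical process one takes the multiplier bootstrap with normal weights. For pointwise results $\mathbf P$ may be a singleton, and then (ii) is automatic.

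\subsubsection{Examples}

\begin{example}[Maxima]\label{e1}
Let $\phi(\theta)=\sup_{a\in\mathbf A}\theta(a)$ on $\ell^\infty(\mathbf A)$. This covers intersection bounds, conditional moment inequalities and support function statistics. Absolute values, norms and largest eigenvalues are likewise suprema of linear forms.
\end{example}

\begin{example}[Orderings of Distributions]
The stochastic dominance criterion $\int(\theta^{(1)}-\theta^{(2)})_+\,d\mu$, with $\mu$ a finite measure, is convex and Lipschitz for the supremum norm. So is the density ratio criterion $\|\mathcal M\theta-\theta\|_{L^2[0,1]}$, where $\mathcal M$ is the least concave majorant, because $\mathcal M\theta-\theta$ is nonnegative and pointwise convex in $\theta$.
\end{example}

\begin{example}[Shape Restrictions]\label{e3}
The distance from $\theta$ to a closed convex set, such as the set of monotone functions or of positive semidefinite matrices, is convex and $1$-Lipschitz.
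\end{example}

A convex function of a smooth transformation $\psi(\theta)$ is handled by taking $\psi(\hat\theta_n)$ as the estimator.

\subsection{Gaussian Laws}

We use the following standard facts (Bogachev, 1998, Chapters 2--5). Let $\G\sim\gamma\in\mathcal G$.

\begin{itemize}
\item[(G1)] $\G=\sum_i\xi_ie_i$ almost surely and in mean square, where the $\xi_i$ are independent standard normal and $\{e_i\}$ is a finite or countable orthonormal basis of the Cameron--Martin space $H$. The space $H$, with inner product $\langle\cdot,\cdot\rangle$ and norm $|\cdot|_H$, embeds continuously in $\D$. Its closure $\D_\gamma$ is separable and is the support of $\gamma$.
\item[(G2)] For $\ell$ in the dual of $\D$, the vector $E[\ell(\G)\G]$ lies in $H$ and has squared norm $E[\ell(\G)^2]$. Such vectors are dense in $H$. For $h=\sum_ih_ie_i\in H$, the law of $\G+h$ has density $\exp\{\sum_ih_i\xi_i-|h|_H^2/2\}$ with respect to $\gamma$.
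\item[(G3)] $E[e^{\lambda\|\G\|}]<\infty$ for all $\lambda$. If $\gamma_n\to\gamma$ in $\mathcal G$, then Fernique's bound and Skorokhod's representation give $\G_n\sim\gamma_n$ with $E\|\G_n-\G\|^2\to0$. Uniformly tight subsets of $\mathcal G$ are relatively compact in $\mathcal G$.
\item[(G4)] If $g$ is continuous and $|g(x+h)-g(x)|\le\kappa|h|_H$ for all $x\in\D$ and $h\in H$, then $P(g(\G)>\operatorname{med}g(\G)+\kappa t)\le1-\Phi(t)$ for $t\ge0$.
\item[(G5)] If $\G'$ is an independent copy of $\G$, $\rho\in[0,1]$ and $S$ is Borel, then by hypercontractivity $P(\G\in S,\ \rho\G+\sqrt{1-\rho^2}\,\G'\in S)\le\gamma(S)^{2/(1+\rho)}$.
\end{itemize}

\section{A Pivot for Convex Functions}

\subsection{Construction}

Fix $\phi$ satisfying Assumption \ref{a1} and $\G\sim\gamma\in\mathcal G$. For $x\in\D$ let $u(x,s)\equiv E[\phi(x+s\G)]$, and define
\begin{equation}
u(x)\equiv u(x,1),\qquad b(x)\equiv\partial_su(x,1),\qquad m(x)\equiv u(x)-2b(x),\qquad v(x)\equiv E[\phi(x+\G)\G].
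\end{equation}
Lemma \ref{L1} shows that $b$ exists and that $v$ is bounded and Lipschitz. Hence $\dot x_t=v(x_t)$, $x_0=x$, has a unique solution for $t\in\R$, which we call the flow line through $x$. For $c\in\R$ let
\begin{equation}
w(x,t)\equiv\exp\Big\{\int_0^t(c-m(x_\tau))d\tau\Big\},\qquad A(x)\equiv\int_0^\infty w(x,t)dt,\qquad B(x)\equiv\int_0^\infty w(x,-t)dt .
\end{equation}
The $p$-value and the lower confidence bound at level $1-\alpha\in(0,1)$ are
\begin{equation}
p(x,c)\equiv\frac{A(x)}{A(x)+B(x)},\qquad L_\alpha(x)\equiv\inf\{c:p(x,c)>\alpha\}.
\end{equation}
We set $p=1$ if $A=\infty$, and $p=0$ if $A<\infty=B$. The function $p(x,\cdot)$ is nondecreasing with limits zero and one, so $L_\alpha(x)$ is finite. When needed we write $p(x,c;\phi,\gamma)$ and $L_\alpha(x;\phi,\gamma)$.

\subsection{The Gaussian Model}

We call $\phi$ \emph{conical at} $\theta$ if $\phi(\theta+th)-\phi(\theta)=t\{\phi(\theta+h)-\phi(\theta)\}$ for all $t\ge0$ and $h\in\D_\gamma$. Let $\phi^\infty(h)\equiv\sup_x\{\phi(x+h)-\phi(x)\}$ be the recession function of $\phi$. It is convex and positively homogeneous, and it equals $\phi$ when $\phi$ is itself positively homogeneous. Let $q_{1-\alpha}(\phi)$ be the $1-\alpha$ quantile of $\phi^\infty(\G)$.

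\begin{theorem}\label{T1}
Let Assumption \ref{a1} hold, let $\theta\in\D$ and $\G\sim\gamma\in\mathcal G$ be arbitrary, and let $X=\theta+\G$.
\begin{itemize}
\item[(i)] $P(p(X,\phi(\theta))\le\alpha)\le\alpha$ and $P(L_\alpha(X)\le\phi(\theta))\ge1-\alpha$ for all $\alpha\in(0,1)$.
\item[(ii)] If $\phi$ is conical at $\theta$ and not constant on $\theta+\D_\gamma$, then $p(X,\phi(\theta))$ is uniform on $(0,1)$ and both inequalities are equalities.
\item[(iii)] If $\phi$ is affine and $\sigma^2\equiv\operatorname{Var}\phi(\G)>0$, then $p(x,c)=1-\Phi(\{\phi(x)-c\}/\sigma)$ and $L_\alpha(x)=\phi(x)-z_{1-\alpha}\sigma$.
\item[(iv)] If $\alpha\le1/5$, then $p(x,c)<\alpha$ whenever $c<\phi(x)-4q_{1-\alpha}(\phi)$. Thus $L_\alpha(x)\ge\phi(x)-4q_{1-\alpha}(\phi)$ for every $x\in\D$.
\end{itemize}
\end{theorem}

The mechanism is easiest to see when $\G\sim N(0,I_d)$. Then $v=\nabla u$, and $b=\Delta u$ by the heat equation. Given the flow line, the time coordinate of $X$ has a density equal to a Gaussian factor times a Jacobian. Its logarithmic derivative is
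\begin{equation}\label{score}
b(x_t)-\langle\nabla u(x_t),x_t-\theta\rangle ,
\end{equation}
which appears to depend on the whole vector $\theta$. However, $u(x,s)$ is \emph{jointly} convex in the location $x$ and the scale $s$, and $u(\theta,0)=\phi(\theta)$. Evaluating the tangent plane at $(x,1)$ at the point $(\theta,0)$ gives
\begin{equation}
\langle\nabla u(x),x-\theta\rangle\ \ge\ u(x)-b(x)-\phi(\theta),
\end{equation}
with equality if $\phi$ is conical at $\theta$. So \eqref{score} is at most $\phi(\theta)-m(x_t)$, and equals it in the conical case. The proof makes this argument work in infinite dimensions, where there is no Lebesgue measure to disintegrate.

\begin{remark}
Part (ii) is consistent with the impossibility results of Hirano and Porter (2012). Equality is asserted at the vertex of a cone. At nearby points the bound remains valid but may be conservative.
\end{remark}

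\subsubsection{Examples Revisited}

\noindent{\bf Example \ref{e3} (cont.)} Let $\G\sim N(0,I_d)$ and let $\phi(x)=|x|$ be the Euclidean distance to $\{0\}$. The flow lines are rays, so $p(x,0)$ is a decreasing function of $|x|$. It is uniform when $\theta=0$, and hence $p(x,0)=P(\chi^2_d\ge|x|^2)$. In the same way $\phi(x)=x_+$ on $\R$ gives $p(x,0)=1-\Phi(x)$. We thus recover the chi-squared test and the one-sided $z$-test.

\medskip
\noindent{\bf Example \ref{e1} (cont.)} Let $\phi(x)=\max\{x^{(1)},x^{(2)}\}$ and $\G\sim N(0,I_2)$. At $x=(y,y)$ we have $u(x,s)=y+s/\sqrt\pi$ for $s\ge0$ and $v(x)=(1/2,1/2)$. Therefore
\[
L_{0.05}(x)=y-\pi^{-1/2}-z_{0.95}/\sqrt2\approx y-1.727 .
\]
For comparison, the least favorable critical value is about $1.955$, and that for a single mean is $1.645$.

\subsection{The Bootstrap}

We apply the construction at $x=\hat\theta_n$, with noise $\G^*/r_n$ where $\G^*\sim\hat\gamma_n$ given the data. We denote the resulting $p$-value by $\hat p_n(c)$ and the bound by $\hat L_{n,\alpha}$. Both are deterministic functions of the estimate and of the estimated law of its error. In particular, the sample size enters only through that law.

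\begin{theorem}\label{T2}
Let Assumption \ref{a2} hold and fix $K<\infty$.
\begin{itemize}
\item[(i)] For every $\delta>0$, with the first supremum taken over all $\phi$ satisfying Assumption \ref{a1},
\[
\limsup_{n\to\infty}\ \sup_\phi\ \sup_{P\in\mathbf P}P\big(\hat L_{n,\alpha}>\phi(\theta(P))+\delta/r_n\big)\le\alpha .
\]
\item[(ii)] Suppose $\D=\R^d$ and the eigenvalues of the covariance matrices of the $\gamma_P$ are bounded away from zero. Fix $\kappa>0$ and restrict the supremum to those $\phi$ for which
\begin{equation}\label{steep}
\sup_{\|h\|\le t}\phi(x+h)\ge\phi(x)+\kappa t\qquad\text{for all }x\in\R^d,\ t>0 .
\end{equation}
Then $\limsup_n\sup_\phi\sup_PP(\hat p_n(\phi(\theta(P)))\le\alpha)\le\alpha$, and (i) holds with $\delta=0$.
\end{itemize}
\end{theorem}

Condition \eqref{steep} holds for maxima, norms, largest eigenvalues and signed distances. The next theorem shows that uniformity costs no coverage at any fixed distribution.

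\begin{theorem}\label{T3}
Let Assumptions \ref{a1} and \ref{a2} hold. Fix $P\in\mathbf P$, write $\theta_0=\theta(P)$ and $\gamma=\gamma_P$, and suppose $\phi'_{\theta_0}$ is not identically zero on $\D_\gamma$. Then
\begin{equation}\label{exact}
\lim_{\delta\downarrow0}\limsup_{n\to\infty}\big|P\big(\hat L_{n,\alpha}>\phi(\theta_0)+\delta/r_n\big)-\alpha\big|=0 .
\end{equation}
Suppose in addition that either $\phi'_{\theta_0}$ takes a negative value on $\D_\gamma$, or $\D=\R^d$ and $\gamma$ is nonsingular. Then $\hat p_n(\phi(\theta_0))$ converges in law to the uniform distribution on $(0,1)$.
\end{theorem}

Under the last condition, $\Phi^{-1}(1-\hat p_n(\phi(\theta_0)))$ is asymptotically standard normal whether or not $\phi$ is differentiable at $\theta_0$. It plays the role that the $t$-statistic plays in the ordinary Delta method.

A uniformly valid upper bound is much easier to obtain, because $\phi$ lies above its tangent planes. The percentile bootstrap suffices, and we obtain a two-sided interval.

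\begin{corollary}\label{C1}
Let Assumptions \ref{a1} and \ref{a2} hold, and let $\hat U_{n,\alpha}$ be the $1-\alpha$ quantile of $\phi(\hat\theta_n+\G^*/r_n)$ given the data. For every $\delta>0$,
\[
\limsup_{n\to\infty}\sup_{P\in\mathbf P}P\big(\phi(\theta(P))\notin[\hat L_{n,\alpha/2}-\delta/r_n,\ \hat U_{n,\alpha/2}+\delta/r_n]\big)\le\alpha .
\]
\end{corollary}

\begin{remark}
The bound $\hat L_{n,\alpha}$ does not involve $\delta$. The tolerance cannot be dropped from Theorem \ref{T2}(i). Indeed, if $\phi$ is linear and vanishes on the support of $\hat\gamma_n$, then $\hat L_{n,\alpha}=\phi(\hat\theta_n)$, and Assumption \ref{a2} permits a bias of order $o(1/r_n)$. Outside the cases identified above, a test should therefore reject when $\hat L_{n,\alpha}>\delta/r_n$. Here $\delta$ is the counterpart of the infinitesimal uniformity factor of Andrews and Shi (2013).
\end{remark}

\begin{remark}
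The flow line does not depend on $c$ or $\alpha$, so one differential equation delivers all tests and bounds. As is customary for the bootstrap, we treat expectations under $\hat\gamma_n$ as exact. We do not analyze simulation or discretization error.
\end{remark}

\subsection{Local Analysis}

We now consider arbitrary sequences $P_n\in\mathbf P$, contiguous or not, and functions $\phi_n$ that satisfy Assumption \ref{a1} with a common $K$. Let $\theta_n=\theta(P_n)$, and suppose that for some $\gamma\in\mathcal G$ and $f:\D_\gamma\to\R$,
\begin{equation}\label{local}
\gamma_{P_n}\to\gamma,\qquad f_n(h)\equiv r_n\{\phi_n(\theta_n+h/r_n)-\phi_n(\theta_n)\}\to f(h)\quad\text{for all }h\in\D_\gamma .
\end{equation}
Every sequence has a subsequence of this kind. This follows from (G3) and a diagonal argument, since $f_n(0)=0$, each $f_n$ is $K$-Lipschitz, and $\D_\gamma$ is separable. The limit $f$ is convex and $K$-Lipschitz. For fixed $P$ and $\phi$ it equals $\phi'_{\theta_0}$.

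\begin{theorem}\label{T4}
Let Assumption \ref{a2} and \eqref{local} hold, and let $\G\sim\gamma$. Then, under $P_n$:
\begin{itemize}
\item[(i)] $\hat p_n(\phi_n(\theta_n)+c/r_n)\Lto p(\G,c;f,\gamma)$ for every $c>\inf_{\D_\gamma}f$. The same holds for $c=0$ if $\D=\R^d$, $\gamma$ is nonsingular and $f\not\equiv0$.
\item[(ii)] If $f$ is linear and $\sigma^2\equiv\operatorname{Var}f(\G)>0$, then $r_n\{\phi_n(\hat\theta_n)-\hat L_{n,\alpha}\}=z_{1-\alpha}\sigma+o_p(1)$.
\item[(iii)] If $f\not\equiv0$ and $\alpha\le1/5$, then $r_n\{\phi_n(\hat\theta_n)-\hat L_{n,\alpha}\}\le4q_{1-\alpha}(f)+o_p(1)$.
\end{itemize}
\end{theorem}

By part (i), the procedure responds only to the local shape $f$. For the maximum of two means, part (ii) applies as soon as the gap between the means, measured in standard errors, diverges at any rate. A moment selection rule discards the smaller mean only once the gap exceeds its threshold.

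For part (iii), let $\phi$ be fixed and $r_n\{\theta_n-\theta_0\}\to h\in\D_\gamma$. Then $f=\phi'_{\theta_0}(h+\cdot)-\phi'_{\theta_0}(h)$, so $q_{1-\alpha}(f)$ is the $1-\alpha$ quantile of $\phi'_{\theta_0}(\G)$. This is the infeasible critical value that Fang and Santos estimate, and our bound adapts to it within a factor that does not depend on the dimension. The two tests differ at kinks, and we do not claim that either dominates the other.

\subsection{Nonconvex Functions}

Our uniformity results use convexity. Pointwise exactness without tuning does not require it, provided randomization is allowed. The device below is a Gaussian version of the parallel sampling scheme of Besag and Clifford (1989).

\begin{proposition}\label{P1}
Let $(r_n\{\hat\theta_n-\theta_0\},\G_0^*,\dots,\G_M^*)$ converge jointly in law to independent draws from $\gamma\in\mathcal G$. Let $\phi:\D\to\R$ be Hadamard directionally differentiable at $\theta_0$ tangentially to $\D_\gamma$, and let $\phi'_{\theta_0}(\G)$ have a continuous cdf. Define
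\[
T_j\equiv2\phi(\hat\theta_n)-\phi\big(\hat\theta_n+\{\G_0^*+\sqrt2\,\G_j^*\}/r_n\big),\qquad j=1,\dots,M .
\]
Then $\#\{j:T_j>\phi(\theta_0)\}$ is asymptotically uniform on $\{0,\dots,M\}$.
\end{proposition}

The first hypothesis is a standard form of bootstrap consistency for $\hat\theta_n$ (B\"ucher and Kojadinovic, 2019). Order statistics of the $T_j$ thus give asymptotically exact intervals. These intervals depend on the single draw $\G_0^*$, and for large $M$ they are $\sqrt2$ times as long as Delta method intervals at smooth points. The pivot \eqref{intro} has neither drawback.

\section{Convex Set Membership}

Let $\Lambda\subset\D$ be a known closed convex set, and consider
\begin{equation}
H_0:\theta(P)\in\Lambda\qquad\qquad H_1:\theta(P)\notin\Lambda .
\end{equation}
When $\D$ is a Hilbert space, we may take $\phi$ to be the distance to $\Lambda$. Theorem \ref{T2}(i) then gives size control uniformly over $P$ and $\Lambda$. For $\theta_0\in\Lambda$ the derivative $\phi'_{\theta_0}$ is the distance to the tangent cone of $\Lambda$ at $\theta_0$ (see Fang and Santos, 2019). So \eqref{exact} holds unless that cone contains the support of $\G$. No tangent cone has to be estimated.

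In $\R^d$ the tolerance $\delta$ can be removed. Let $\mathcal C$ be the class of all nonempty closed convex proper subsets of $\R^d$. For $\Lambda\in\mathcal C$ we use the signed distance
\begin{equation}\label{signed}
\phi_\Lambda(x)\equiv\sup_{|a|=1}\ \inf_{y\in\Lambda}a'(x-y),
\end{equation}
and we reject $H_0$ when $\hat p_n(0)\le\alpha$.

\begin{theorem}\label{T5}
Let Assumption \ref{a2} hold with $\D=\R^d$ and $\gamma_P=N(0,\Sigma_P)$, where the eigenvalues of $\Sigma_P$ are bounded away from zero.
\begin{itemize}
\item[(i)] $\limsup_n\ \sup_{\Lambda\in\mathcal C}\ \sup_{P:\theta(P)\in\Lambda}P(\hat p_n(0)\le\alpha)\le\alpha$.
\item[(ii)] $P(\hat p_n(0)\le\alpha)\to\alpha$ for every $\Lambda\in\mathcal C$ and every $P$ with $\theta(P)$ on the boundary of $\Lambda$.
\item[(iii)] If moreover $\Lambda$ has a unique outer unit normal $a$ at $\theta(P)$, then
\[
\hat p_n(0)=1-\Phi\big(r_na'\{\hat\theta_n-\theta(P)\}/\sqrt{a'\Sigma_Pa}\big)+o_p(1).
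\]
\item[(iv)] $P_n(\hat p_n(0)\le\alpha)\to1$ whenever $r_n\operatorname{dist}(\theta(P_n),\Lambda_n)\to\infty$.
\end{itemize}
\end{theorem}

Cox and Shi (2023) prove counterparts of (i)--(iii) for their refined conditional chi-squared test when $\Lambda$ is defined by a fixed number of linear inequalities. Theorem \ref{T5} allows curved sets, such as the positive semidefinite cone, and any number of constraints. It requires no constraint qualification.

\section{Conclusion}

For convex functions, uniformly valid and pointwise exact inference does not require estimating the directional derivative. Conditioning on a flow line of the bootstrap average reduces the problem to one scalar parameter, in any dimension. Two questions remain open: whether a nonrandomized procedure with comparable properties exists for nonconvex functions, and how large the error of the asymptotic approximation is in finite samples.

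\appendix
\numberwithin{equation}{section}
\section{Proof of Main Results}

We write $\sigma(x)\equiv|v(x)|_H$ and $\beta\equiv E[\phi^\infty(\G)]\le KE\|\G\|$. Lemmas \ref{L1}--\ref{L4} follow the main proofs and do not depend on them. The proof of Theorem \ref{T4} uses only the lemmas and Theorem \ref{T1}.

\pf{Proof of Theorem \ref{T1}} For (i) and (ii), set $c=\phi(\theta)$. If $\phi$ is constant on $\theta+\D_\gamma$, then $v=0$ and $m=c$ there. In that case $A(X)=\infty$ and $p(X,c)=1$, so (i) holds. Otherwise $\sigma(X)>0$ and $A(X)<\infty$ almost surely, by Lemma \ref{L1}(v)--(vi).

We next show that $B(X)<\infty$ almost surely. Let $S_k=\{x:|u(x)|\le k,\ \sigma(x)\ge1/k\}$. Along a flow line $u$ increases at rate $\sigma^2$, so the line spends time at most $2k^3$ in $S_k$. Apply Lemma \ref{L3} with $F(y)=1\{y_t\in S_k\}$, for which $F(X_{-t})=1\{X\in S_k\}$, and integrate over $t$. This gives
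\[
E[1\{X\in S_k\}B(X)]\le\int_0^\infty P(X_t\in S_k)\,dt\le2k^3 .
\]
Since $X\in\bigcup_kS_k$ almost surely, the claim follows.

Let $Z=A+B$ and $\Omega=\{x:Z(x)<\infty\}$, so that $P(X\in\Omega)=1$. From $w(x_s,t)=w(x,s+t)/w(x,s)$ we see that $\Omega$ is invariant under the flow and that, on $\Omega$,
\begin{equation}\label{cocycle}
Z(x_s)=\frac{Z(x)}{w(x,s)},\qquad p(x_s,c)=\frac1{Z(x)}\int_s^\infty w(x,t)\,dt .
\end{equation}
Let $R=\{x\in\Omega:p(x,c)\le\alpha\}$ and $N=\Omega\setminus R$. By \eqref{cocycle}, for $x\in\Omega$ the set $\{s:x_s\in R\}$ is a right half-line with mass $\alpha$ under the probability density $w(x,\cdot)/Z(x)$. Define
\[
F_t(y)\equiv1\{y\in N,\ y_t\in R\}\,w(y,t)/Z(y).
\]
By \eqref{cocycle}, $F_t(x_{-t})=1\{x_{-t}\in N,\ x\in R\}/Z(x)$. Therefore
\[
\int_0^\infty F_t(x)\,dt=\alpha1\{x\in N\},\qquad\int_0^\infty F_t(x_{-t})w(x,-t)\,dt=(1-\alpha)1\{x\in R\}.
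\]
Applying Lemma \ref{L3} to each $F_t$ and integrating over $t$ yields $(1-\alpha)P(X\in R)\le\alpha P(X\in N)$. That is, $P(X\in R)\le\alpha$, with equality in the conical case. The claims about $L_\alpha$ follow because $L_\alpha(x)>c$ implies $p(x,c)\le\alpha$. Conversely, $p(x,c)<\alpha$ implies $L_\alpha(x)>c$ when $\sigma(x)>0$, by Lemma \ref{L1}(vi).

For (iii), note that $m=\phi$ and $\phi(x_t)=\phi(x)+\sigma^2t$. The claim follows from
\begin{equation}\label{gauss}
\int_0^\infty e^{-at-\sigma^2t^2/2}dt\Big/\int_{-\infty}^\infty e^{-at-\sigma^2t^2/2}dt=1-\Phi(a/\sigma).
\end{equation}

For (iv), write $q=q_{1-\alpha}(\phi)$, $z=z_{1-\alpha}$ and $\bar\sigma=\sup\{\phi^\infty(h):|h|_H\le1\}$. Then $\sigma(x)\le\bar\sigma$ by Lemma \ref{L1}(ii). For $|h|_H\le1$, the Hahn--Banach theorem gives a continuous linear $\ell\le\phi^\infty$ with $\ell(h)=\phi^\infty(h)$. The standard deviation of $\ell(\G)$ is at least $\ell(h)$, so $q\ge z\bar\sigma$. Integrating (G4) gives $\beta\le q+\bar\sigma/\sqrt{2\pi}$. Since $z\ge0.84>\sqrt{2/\pi}$, we obtain $2\beta+z\bar\sigma\le2q+2z\bar\sigma\le4q$.

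Now let $c<\phi(x)-4q$ and $a=u(x)-2\beta-c$. Since $u\ge\phi$ by Jensen's inequality, $a>z\sigma(x)$. By \eqref{mb} below, $w(x,t)$ is at most $e^{-at-\sigma(x)^2t^2/2}$ for $t\ge0$ and at least this quantity for $t\le0$. If $\sigma(x)>0$, then \eqref{gauss} gives $p(x,c)\le1-\Phi(a/\sigma(x))<\alpha$. If $\sigma(x)=0$, then $A<\infty=B$ and $p(x,c)=0$. \qed

\pf{Proof of Theorem \ref{T2}} Choose a subsequence and pairs $(\phi_n,P_n)$ along which the limit superior is attained and \eqref{local} holds. The event in (i) implies $\hat p_n(\phi_n(\theta_n)+\delta/r_n)\le\alpha$. Since $\delta>0=f(0)$, Theorem \ref{T4}(i) applies with $c=\delta$. The Portmanteau theorem then bounds the limit by
\[
P(p(\G,\delta;f,\gamma)\le\alpha)\le P(p(\G,0;f,\gamma)\le\alpha)\le\alpha .
\]
The last step is Theorem \ref{T1}(i) on the Banach space $\D_\gamma$.

In (ii) the limit $\gamma$ is nonsingular. Also $f_n\to f$ uniformly on the unit ball, so $\sup_{\|h\|\le1}f(h)\ge\kappa$ and $f\not\equiv0$. Theorem \ref{T4}(i) therefore applies with $c=0$, and the same argument concludes. \qed

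\pf{Proof of Theorem \ref{T3}} Here \eqref{local} holds with $f=\phi'_{\theta_0}$, which is conical at zero and not constant. By Theorem \ref{T1}(ii), $p(\G,0;f,\gamma)$ is uniform. The last claim is then Theorem \ref{T4}(i) with $c=0$.

For \eqref{exact}, note that $\hat p_n(\phi(\theta_0)+2\delta/r_n)<\alpha$ implies $\hat L_{n,\alpha}>\phi(\theta_0)+\delta/r_n$. Theorem \ref{T4}(i) thus gives
\[
\liminf_{n\to\infty}P(\hat L_{n,\alpha}>\phi(\theta_0)+\delta/r_n)\ge P(p(\G,2\delta;f,\gamma)<\alpha).
\]
By Lemma \ref{L1}(v)--(vi), the right side increases to $P(p(\G,0;f,\gamma)<\alpha)=\alpha$ as $\delta\downarrow0$. Theorem \ref{T2}(i) gives the matching upper bound. \qed

\pf{Proof of Theorem \ref{T4}} Let $Y_n=r_n\{\hat\theta_n-\theta_n\}$. Passing from $(\phi_n,\G^*/r_n)$ to $(f_n,\G^*)$ multiplies $v$ by $r_n^2$ and replaces $m$ by $r_n\{m-\phi_n(\theta_n)\}$. The flow line $x_t$ becomes $r_n\{x_{r_nt}-\theta_n\}$, and $A$ and $B$ are both divided by $r_n$. Hence
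\begin{equation}\label{equiv}
\hat p_n(\phi_n(\theta_n)+c/r_n)=p(Y_n,c;f_n,\hat\gamma_n),\qquad r_n\{\hat L_{n,\alpha}-\phi_n(\theta_n)\}=L_\alpha(Y_n;f_n,\hat\gamma_n).
\end{equation}
By Assumption \ref{a2}, $(Y_n,\hat\gamma_n)\Lto(\G,\gamma)$ in $\D\times\mathcal G$. We use the extended continuous mapping theorem (van der Vaart and Wellner, 1996, Theorem 1.11.1) in the following form.
\begin{itemize}
\item[(M)] Let $S\subseteq\D_\gamma$ satisfy $\gamma(S)=1$. Suppose $g_n(x_n,\gamma_n)\to g(x)$ along any subsequence on which $x_n\to x\in S$ and $\gamma_n\to\gamma$. Then $g_n(Y_n,\hat\gamma_n)\Lto g(\G)$.
\end{itemize}
When $f\not\equiv0$ we may take $S=\{x\in\D_\gamma:\sigma(x)>0\}$, by Lemma \ref{L1}(v).

Part (i) follows from (M), Lemma \ref{L2}(iii) and Lemma \ref{L4}. In part (ii) we have $\inf f=-\infty$. By Lemma \ref{L2}(iii) and Theorem \ref{T1}(iii), $p(x_n,c;f_n,\gamma_n)\to1-\Phi(\{f(x)-c\}/\sigma)$ for all $c$. Hence $f_n(x_n)-L_\alpha(x_n;f_n,\gamma_n)\to z_{1-\alpha}\sigma$, and (M) applies.

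In part (iii), let $\sigma(x)>0$ and $c<f(x)-4q_{1-\alpha}(f)$. By Theorem \ref{T1}(iv) and Lemma \ref{L2}(ii), eventually $p(x_n,c;f_n,\gamma_n)<\alpha$, and so $L_\alpha(x_n;f_n,\gamma_n)\ge c$. Thus the positive part of $f_n(x_n)-L_\alpha(x_n;f_n,\gamma_n)-4q_{1-\alpha}(f)$ tends to zero, and (M) applies again. \qed

\pf{Proof of Corollary \ref{C1}} By Theorem \ref{T2}(i), it suffices to show for every $\alpha$ that $\limsup_nP_n(\hat U_{n,\alpha}<\phi(\theta_n)-\delta/r_n)\le\alpha$ under \eqref{local}. Let $\chi$ be Lipschitz with $1_{(-\infty,-\delta]}\le\chi\le1_{(-\infty,-\delta/2]}$. The event implies $\int\chi(f_n(Y_n+y))\hat\gamma_n(dy)\ge1-\alpha$. By (M) and (G3), this integral converges in law to $\int\chi(f(\G+y))\gamma(dy)$.

Let $\ell\le f$ be a continuous linear subgradient of $f$ at zero, and let $s$ be the standard deviation of $\ell(\G)$. The limit is at most $\gamma\{y:\ell(\G)+\ell(y)\le-\delta/2\}$. It can reach $1-\alpha$ only if $\ell(\G)\le-z_{1-\alpha}s-\delta/2$, which has probability at most $\alpha$. The Portmanteau theorem concludes. \qed

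\pf{Proof of Proposition \ref{P1}} Let $f=\phi'_{\theta_0}$, and let $\G,\G_0,\dots,\G_M$ be the independent limits. Put $W=(\G+\G_0)/2$, $V_0=\G$ and $V_j=W+\G_j/\sqrt2$ for $j\ge1$. The directional Delta method (Fang and Santos, 2019, Theorem 2.1) and positive homogeneity give, jointly in $j$,
\[
r_n\{T_j-\phi(\theta_0)\}\Lto2f(\G)-f(\G+\G_0+\sqrt2\,\G_j)=2\{f(V_0)-f(V_j)\}.
\]
Now $V_0=W+\tilde\G/\sqrt2$, where $\tilde\G=(\G-\G_0)/\sqrt2$ has law $\gamma$ and is independent of $W$. So $V_0,\dots,V_M$ are exchangeable, and each pair has the law in (G5) with $\rho=1/2$.

It remains to exclude ties. Partition $\R$ into $k$ intervals of equal probability under the law of $f(\G)$. Then (G5) gives $P(f(V_i)=f(V_j))\le k\cdot k^{-4/3}$ for $i\ne j$ and every $k$. Hence ties have probability zero, and the rank of $f(V_0)$ is uniform. The continuous mapping theorem concludes. \qed

\begin{lemma}\label{L1}
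Let Assumption \ref{a1} hold and $\gamma\in\mathcal G$. For all $x,y,\theta\in\D$:
\begin{itemize}
\item[(i)] $b(x)$ exists and $0\le b(x)\le\beta$.
\item[(ii)] $v(x)\in H$, $\sigma(x)^2\le K^2E\|\G\|^2$ and $|v(x)-v(y)|_H\le K\|x-y\|$. The derivative of $u$ at $x$ in the direction $h\in H$ is $\langle v(x),h\rangle$.
\item[(iii)] If $x-\theta\in H$, then $u(x)-b(x)-\phi(\theta)\le\langle v(x),x-\theta\rangle$, with equality if $\phi$ is conical at $\theta$.
\item[(iv)] $t\mapsto u(x_t)$ is convex, with derivative $\sigma(x_t)^2$.
\item[(v)] If $\phi$ is not constant on $\theta+\D_\gamma$, then $\sigma(\theta+\G)>0$ almost surely.
\item[(vi)] $p(x,\cdot)$ is nondecreasing with limits zero and one. If $\sigma(x)>0$, then $A(x)<\infty$ for every $c$, and $p(x,\cdot)$ is right continuous.
\end{itemize}
\end{lemma}

\pf{Proof} (i) The function $u(x,\cdot)$ is convex and even, and its right derivative is at most $\beta$. This gives the bounds. For existence, let $D(y,h)=\phi'_y(h)+\phi'_y(-h)$, which is $2K$-Lipschitz in $h$. By dominated convergence, the right and left derivatives of $u(x,\cdot)$ at $s=1$ differ by $E[D(x+\G,\G)]$. Let $\G^k=\sum_{i\le k}\xi_ie_i$. A convex function on $\R^k$ is differentiable almost everywhere, so conditioning on $\G-\G^k$ shows that $D(x+\G,\G^k)=0$ almost surely. The difference is therefore at most $2KE\|\G-\G^k\|$, which tends to zero.

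(ii) By (G1), $v(x)=\sum_iE[\{\phi(x+\G)-\phi(x)\}\xi_i]e_i$. The two bounds follow from Bessel's inequality. The last claim follows by differentiating the density in (G2). In particular, $t\mapsto x_t-x$ is a continuously differentiable curve in $H$.

(iii) Let $h=x-\theta$. The function $g(\epsilon,s)=u(x-\epsilon h,s)$ is convex on $\R^2$. At $(0,1)$ it has partial derivatives $-\langle v(x),h\rangle$ and $b(x)$, and so it is differentiable there. Thus
\[
\phi(\theta)=g(1,0)\ge g(0,1)-\langle v(x),h\rangle-b(x).
\]
If $\phi$ is conical at $\theta$, then $g(1-s,s)=E[\phi(\theta+s(h+\G))]$ is affine in $s\ge0$, and equality holds.

(iv) The formula for the derivative follows from (ii). By convexity of $u$, $\langle v(y)-v(y'),y-y'\rangle\ge0$ whenever $y-y'\in H$. Hence $|x_{t+\epsilon}-x_t|_H$ is nondecreasing in $t$. Dividing by $\epsilon\downarrow0$ shows that $\sigma(x_t)$ is nondecreasing.

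(v) Suppose $P(\sigma(\theta+\G)=0)>0$, and fix $i$. By Fubini's theorem there is a $y$ such that $a\mapsto u(y+ae_i)$ has derivative zero on a set of positive Lebesgue measure. This function is the convolution of a Lipschitz function with a normal density. It is therefore real analytic, and so constant. Since $u$ is Lipschitz, it is bounded on every parallel line, and by convexity it is constant on each such line. As $i$ was arbitrary, $u$ is constant on $\theta+\D_\gamma$. Then $\phi\le u$ is convex and bounded above on this affine space, so it is constant there.

(vi) By (i) and (iv),
\begin{equation}\label{mb}
m(x_t)\ge u(x)-2\beta+\sigma(x)^2t\quad(t\in\R),\qquad m(x_t)\le u(x)\quad(t\le0).
\end{equation}
The integral $A$ is nondecreasing in $c$, and $B$ is nonincreasing. By \eqref{mb}, $(A,B)$ tends to $(0,\infty)$ as $c\to-\infty$ and to $(\infty,0)$ as $c\to\infty$. If $\sigma(x)>0$, then \eqref{mb} shows that $A$ is finite and continuous in $c$. Finally, $B$ is right continuous in $c$ by monotone convergence. \qed

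\medskip
In Lemmas \ref{L2} and \ref{L4}, objects with subscript $n$ are built from $(f_n,\gamma_n)$, and those without are built from $(f,\gamma)$ on $\D_\gamma$. The flow line through $x_n$ is written $x_{n,t}$.

\begin{lemma}\label{L2}
Let $f_n$ be convex and $K$-Lipschitz on $\D$. Let $\gamma_n\to\gamma$ in $\mathcal G$, $f_n\to f$ pointwise on $\D_\gamma$, and $x_n\to x\in\D_\gamma$.
\begin{itemize}
\item[(i)] $(u_n,b_n,v_n)(x_n)\to(u,b,v)(x)$. Moreover $x_{n,t}\to x_t$ for every $t$, and $w_n(x_n,t)\to w(x,t)$ uniformly on bounded sets of $t$.
\item[(ii)] If $\sigma(x)>0$, then for every $c$ we have $A_n(x_n)\to A(x)<\infty$ and $\limsup_np_n(x_n,c)\le p(x,c)$.
\item[(iii)] If $c>\inf_{\D_\gamma}f$, then $p_n(x_n,c)\to p(x,c)$.
\end{itemize}
\end{lemma}

\pf{Proof} (i) Use the coupling in (G3). For each $s$, the Lipschitz bound and dominated convergence give $f_n(x_n+s\G_n)\to f(x+s\G)$ in mean square. Hence $u_n(x_n,s)\to u(x,s)$, and $v_n(x_n)\to v(x)$ in $\D$. When convex functions on $\R$ converge pointwise, their derivatives converge wherever the limit is differentiable. So $b_n(x_n)\to b(x)$.

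The maps $v_n:\D\to\D$ are uniformly bounded and have the common Lipschitz constant $C=K\sup_nE\|\G_n\|$. Gronwall's inequality gives
\[
\|x_{n,t}-x_t\|\le e^{C|t|}\Big\{\|x_n-x\|+\int_{-|t|}^{|t|}\|v_n(x_\tau)-v(x_\tau)\|d\tau\Big\}\to0 .
\]
Thus $m_n(x_{n,\tau})\to m(x_\tau)$ for each $\tau$, boundedly on bounded intervals. The claim for $w_n$ follows.

(ii) By (i) and Lemma \ref{L1}(iv), $u_n(x_{n,1})-u_n(x_n)\ge\sigma(x)^2/2$ for large $n$. The function $t\mapsto u_n(x_{n,t})$ is convex and nondecreasing, and $b_n\le C$. So there is a constant $C'$ with $m_n(x_{n,t})\ge\sigma(x)^2t/2-C'$ for all $t\ge0$ and large $n$. Dominated convergence gives $A_n(x_n)\to A(x)$, and Fatou's lemma gives $\liminf_nB_n(x_n)\ge B(x)$.

(iii) By (G1) and (G2), there are $\epsilon>0$ and $h=E[\ell(\G)\G]$ with $f(x-h)<c-\epsilon$. Let $h_n=E[\ell(\G_n)\G_n]\in H_n$ and $y_n=x_n-h_n$. Then $h_n\to h$ in $\D$, and $|h_n|_{H_n}^2=E[\ell(\G_n)^2]$ is bounded. Also $f_n(y_n)<c-\epsilon$ for large $n$. Since $x_{n,\tau}-y_n\in H_n$, Lemma \ref{L1}(i) and (iii) give
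\[
m_n(x_{n,\tau})-f_n(y_n)\le\langle v_n(x_{n,\tau}),x_{n,\tau}-y_n\rangle=\frac12\frac{d}{d\tau}|x_{n,\tau}-y_n|^2_{H_n}.
\]
Integrating over $[-t,0]$ yields $w_n(x_n,-t)\le\exp\{|h_n|_{H_n}^2/2-\epsilon t\}$ for $t\ge0$. Hence $B_n(x_n)\to B(x)<\infty$ by dominated convergence.

If $\sigma(x)>0$, part (ii) completes the proof. If $\sigma(x)=0$, then $x_t\equiv x$, and $m(x)\le f(x-h)<c$ by Lemma \ref{L1}(iii). So $A(x)=\infty$, $A_n(x_n)\to\infty$ by Fatou's lemma, and $p_n(x_n,c)\to1=p(x,c)$. \qed

\begin{lemma}\label{L3}
Let Assumption \ref{a1} hold, $X=\theta+\G$ and $c=\phi(\theta)$. For every $t\ge0$ and Borel $F\ge0$,
\begin{equation}\label{cov}
E[F(X_{-t})w(X,-t)]\le E[F(X)],
\end{equation}
with equality if $\phi$ is conical at $\theta$.
\end{lemma}

\pf{Proof} By translation we may assume $\theta=0$ and $c=0$. Suppose first that $H$ has finite dimension, and identify it with $\R^k$ so that $\G\sim N(0,I_k)$. On $\R^k$ the function $u$ is smooth, $v=\nabla u$, and $b=\Delta u$ by the heat equation. By Liouville's formula, $x\mapsto x_{-t}$ is a diffeomorphism with Jacobian $\exp\{-\int_{-t}^0b(x_\tau)d\tau\}$. Also $(|x|^2-|x_{-t}|^2)/2=\int_{-t}^0\langle v(x_\tau),x_\tau\rangle d\tau$. A change of variables therefore gives
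\[
E[F(X)]=E\Big[F(X_{-t})\exp\Big\{\int_{-t}^0\big(\langle v(X_\tau),X_\tau\rangle-b(X_\tau)\big)d\tau\Big\}\Big].
\]
By Lemma \ref{L1}(iii), the integrand in the exponent is at least $m(X_\tau)$, with equality in the conical case. Since $w(X,-t)=\exp\{\int_{-t}^0m(X_\tau)d\tau\}$, this proves the claim.

In general, apply this result to $\G^k=\sum_{i\le k}\xi_ie_i$, with $F$ bounded and continuous. The conical property is inherited by the support of $\G^k$. By Lemma \ref{L2}(i), the integrands on both sides converge almost surely to those in \eqref{cov}. By \eqref{mb}, the $k$-th weight is at most $\exp\{tK(\|\G^k\|+E\|\G\|)\}$. These bounds are uniformly integrable, because $E[e^{\lambda\|\G^k\|}]\le E[e^{\lambda\|\G\|}]<\infty$ for $\lambda>0$ by Jensen's inequality and (G3). So the claim holds for bounded continuous $F\ge0$. Both sides of \eqref{cov} are integrals of $F$ against finite Borel measures on the metric space $\D_\gamma$. The claim therefore extends to all Borel $F\ge0$. \qed

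\begin{lemma}\label{L4}
In the setting of Lemma \ref{L2}, let $\D=\R^d$, let $\gamma$ be nonsingular, and suppose $f_n(0)=0$ and $\sigma(x)>0$. Then $p_n(x_n,0)\to p(x,0)$.
\end{lemma}

\pf{Proof} The $p$-value is unchanged by an invertible linear change of coordinates. Since the covariance matrices converge to a nonsingular limit, we may assume $\gamma_n=\gamma=N(0,I_d)$. By Lemma \ref{L2}(i)--(ii), it suffices to prove
\begin{equation}\label{tail}
\lim_{T\to\infty}\limsup_{n\to\infty}\int_T^\infty w_n(x_n,-t)\,dt=0 .
\end{equation}
For $t\ge0$ let $y_n(t)=x_{n,-t}$ and $J_n(t)=\exp\{-\int_0^tb_n(y_n(\tau))d\tau\}$, and define $y$ and $J$ likewise. Lemma \ref{L1}(iii) with $\theta=0$ gives
\begin{equation}\label{wb}
w_n(x_n,-t)\le e^{|x_n|^2/2}\,e^{-|y_n(t)|^2/2}J_n(t).
\end{equation}
The Hessian of $u_n$ is positive semidefinite with trace $b_n$. Hence $\frac d{dt}\log|\dot y_n(t)|\ge-b_n(y_n(t))$, and so
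\begin{equation}\label{speed}
|\dot y_n(t)|\ge\sigma_n(x_n)J_n(t),\qquad\text{where }\sigma_n(x_n)\to\sigma(x)>0 .
\end{equation}
For $t\le t_3$, convexity gives $\frac12\frac d{dt}|y_n(t)-y_n(t_3)|^2\le u_n(y_n(t_3))-u_n(y_n(t))\le0$. Thus
\begin{equation}\label{sc}
|y_n(t_2)-y_n(t_3)|\le|y_n(t_1)-y_n(t_3)|\qquad\text{whenever }t_1\le t_2\le t_3 .
\end{equation}
A curve in $\R^d$ with property \eqref{sc} has length at most $C_d$ times its diameter, where $C_d$ depends only on $d$ (Manselli and Pucci, 1991; Daniilidis et al., 2015). By \eqref{sc}, an arc of $y_n$ with both endpoints in $\{|y|\le k\}$ has diameter at most $4k$. So the length of $y_n$ inside this ball is at most $4kC_d$. Combining this with \eqref{wb} and \eqref{speed}, we find a constant $C$ such that for all integers $R\ge1$ and large $n$,
\[
\int_0^\infty1\{|y_n(t)|>R\}\,w_n(x_n,-t)\,dt\le C\sum_{k\ge R}(k+1)e^{-k^2/2}.
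\]
The right side tends to zero as $R\to\infty$. In view of \eqref{wb}, it remains to show for fixed $R$ that
\[
\lim_{T\to\infty}\limsup_{n\to\infty}I_n(T)=0,\qquad I_n(T)\equiv\int_T^\infty1\{|y_n(t)|\le R\}J_n(t)\,dt .
\]

Suppose first that the limit curve $y$ is unbounded, and choose $T$ with $|y(T)|>|x|+2R$. For $t\ge T$, \eqref{sc} gives $|y_n(T)|\le|x_n|+2|y_n(t)|$. Hence $I_n(T)=0$ for large $n$.

Suppose next that $y$ is bounded. Then $f$ is not affine, since otherwise $y$ would be a ray traversed at speed $\sigma(x)>0$. The distributional Laplacian of $f$ is therefore a nonzero positive measure. Its Gaussian convolution $b$ is continuous and strictly positive, and so $J(T)\to0$. By Lemma \ref{L2}(i), $b_n\to b$ uniformly on $\{|y|\le R\}$. Thus for some $a>0$ and large $n$ we have $b_n\ge a$ on this ball, and
\[
I_n(T)\le\frac1a\int_T^\infty b_n(y_n(t))J_n(t)\,dt\le\frac{J_n(T)}a\longrightarrow\frac{J(T)}a .
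\]
Letting $T\to\infty$ proves \eqref{tail}. \qed

\section{Results for Section 4}

\pf{Proof of Theorem \ref{T5}} The inner infimum in \eqref{signed} is upper semicontinuous in $a$, and it is finite for some $a$ because $\Lambda\ne\R^d$. So the supremum is attained, and $\phi_\Lambda$ is convex and $1$-Lipschitz. Outside $\Lambda$ it equals the distance to $\Lambda$. On $\Lambda$ it is nonpositive. At a boundary point it is zero, and the maximizers are exactly the outer unit normals. If $a$ is a maximizer at $x$, then $\phi_\Lambda(x+ta)\ge\phi_\Lambda(x)+t$. Hence \eqref{steep} holds with $\kappa=1$, and no directional derivative of $\phi_\Lambda$ vanishes identically.

Under $H_0$ we have $\hat p_n(0)\ge\hat p_n(\phi_\Lambda(\theta(P)))$, so (i) follows from Theorem \ref{T2}(ii). Part (ii) follows from the last claim of Theorem \ref{T3}.

For (iii), let $a_t$ be a maximizer at $\theta(P)+th$. Then $a'h\le\phi_\Lambda(\theta(P)+th)/t\le a_t'h$. By upper semicontinuity, every limit point of $a_t$ as $t\downarrow0$ is a maximizer at $\theta(P)$, and so equals $a$. Thus \eqref{local} holds with $f(h)=a'h$. By Lemma \ref{L2}(iii) and Theorem \ref{T1}(iii), the difference between $p(x_n,0;f_n,\gamma_n)$ and $1-\Phi(a'x_n/\sqrt{a'\Sigma_Pa})$ tends to zero whenever $x_n$ converges and $\gamma_n\to\gamma_P$. Now use \eqref{equiv} and (M).

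For (iv) we may assume $\alpha\le1/5$. We have $\phi_{\Lambda_n}^\infty(h)\le|h|$, and the $1-\alpha$ quantile of $|\G^*|$ is $O_p(1)$. Theorem \ref{T1}(iv) therefore gives $r_n\hat L_{n,\alpha}\ge r_n\operatorname{dist}(\theta(P_n),\Lambda_n)-O_p(1)$. So $\hat L_{n,\alpha}>0$, and hence $\hat p_n(0)\le\alpha$, with probability tending to one. \qed

\end{document}
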